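\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm, bottom=2cm, left=3cm, right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{re}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Polynomial bounds for mass-critical NLS]{Polynomial scattering bounds for mass-critical NLS beyond radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mass-critical nonlinear Schr\"odinger equation in $L^2(\mathbb{R}^N)$,
\[
iu_t+\Delta u=\pm|y|^{-b}|u|^{\frac{4-2b}{N}}u,\qquad x=(y,z)\in\mathbb{R}^k\times\mathbb{R}^{N-k}.
\]
The compactness proofs of large data scattering for equations of this type do not say how large the solution can be. We prove that its spacetime norms grow at most polynomially. For the standard defocusing equation ($b=0$) in any dimension $N\ge3$, every solution of mass $M$ that is invariant under the rotations of one plane satisfies $\iint|u|^{2+4/N}\lesssim M(1+M)^{4+\epsilon}$. For $0<b<2$ and $2\le k\le N$, we obtain scattering and a polynomial bound with no symmetry assumption. For $k=N$ this extends to the focusing equation below the ground state, with a bound that is polynomial in the inverse distance to the threshold. The proof rests on a scale-invariant Virial-Morawetz estimate. It uses neither compactness nor conservation of energy, and it allows rough time-dependent coefficients.
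\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{NLS}
\begin{cases}
iu_t+\Delta u=\mu\, a\,|y|^{-b}|u|^{\alpha}u,\\
u(0)=u_0\in L^2(\mathbb{R}^N),
\end{cases}
\qquad \alpha=\frac{4-2b}{N}.
\end{equation}
Here $x=(y,z)\in\mathbb{R}^k\times\mathbb{R}^{N-k}$, and $\mu=1$ (defocusing case) or $\mu=-1$ (focusing case). The coefficient $a=a(t,y/|y|,z)$ is any measurable function with $0\le a\le1$, the main example being $a\equiv1$. We work in one of two settings:
\begin{itemize}
\item[(A)] either $2\le k\le N$ and $0<b<2$, or $k=1$, $N\ge3$ and $0<b\le\frac{N-2}{N-1}$, with arbitrary $u_0$;
\item[(B)] $N\ge3$, $k=2$, $b=0$, the coefficient $a$ does not depend on $y$, and $u_0$ is radial in $y$.
\end{itemize}
When $a\equiv 1$, setting (A) with $k=N$ is the mass-critical inhomogeneous nonlinear Schr\"odinger equation (INLS). Setting (B) is then the usual mass-critical NLS with axially symmetric data.

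If $u$ solves \eqref{NLS}, then $\lambda^{N/2}u(\lambda^2t,\lambda x)$ solves an equation of the same form. The mass
\[
M=M[u]=\int|u(t)|^2\,dx
\]
is preserved both by this scaling and by the flow. We say that $u$ \textit{scatters} if it is global and $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\pm\infty$. We measure the size of $u$ on a time interval $I$ by the scale-invariant quantity
\begin{equation}\label{defJ}
J[u]=\frac{1}{\alpha+2}\int_I\int a\,|y|^{-b}|u|^{\alpha+2}\,dx\,dt.
\end{equation}

Let us recall what is known when $a\equiv1$. For $b=0$, scattering for radial data was proved by Tao, Visan and Zhang \cite{TVZ}, Killip, Tao and Visan \cite{KTV}, and Killip, Visan and Zhang \cite{KVZ}. Dodson \cite{D3,D2,D1,Df} removed the symmetry assumption. For the INLS, the critical local theory is due to Kim, Lee and Seo \cite{KLS} and to Aloui and Tayachi \cite{AT}. Genoud \cite{G} showed that the threshold for global existence in $H^1$ is $M[Q]$, where the \textit{ground state} $Q$ is the positive radial solution of
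\[
\Delta Q-Q+|x|^{-b}Q^{\alpha+1}=0.
\]
Liu, Miao and Zheng \cite{LMZ} proved scattering for radial $L^2$ data when $N\ge3$. For the recent qualitative theory, including the dynamics at mass $M[Q]$, see Liu \cite{Liu} and the references there.

The large data scattering theorems just quoted are proved by contradiction and concentration-compactness. They show that $J[u]\le C(M)$ on $I=\mathbb{R}$ for some finite $C(M)$, but give no estimate for this function. The question of its true size is familiar from the energy-critical NLS, where the explicit bounds of \cite{B,CKSTT,T} are of tower or exponential type. Our aim is to show that $C(M)$ grows at most polynomially in settings (A) and (B).

There are two difficulties. First, the virial and Morawetz identities involve derivatives of $u$, which the mass does not control. They are usually truncated at a frequency chosen according to the scale of the solution, and one must then follow the changes of that scale in time. Second, when $k<N$, translations and Galilean boosts in $z$ are symmetries of the model problem. A solution may therefore concentrate at several positions and velocities at once, which radial symmetry would forbid.

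We avoid both difficulties by truncating the virial identity in the spectrum of the generator of dilations in $y$. This truncation singles out no length scale, and it ignores the variable $z$. Functions of the dilation generator are a classical tool in linear scattering theory (Perry \cite{P}, Mourre \cite{Mo}). Soffer \cite{S} observed that bounded analytic functions of it can have exactly positive commutators with the free Hamiltonian, and Liu and Soffer \cite{LS} used such observables for radial nonlinear problems. To control the part of the solution discarded by the truncation, we use the axial symmetry in setting (B) and the decay of $|y|^{-b}$ in setting (A). The use of this decay in place of radial symmetry is due to \cite{MMZ,CFGM} and, within Virial-Morawetz arguments, to Murphy \cite{Mu} and Campos and Cardoso \cite{CC}, all for intercritical powers and $H^1$ data.

Concretely, for $\ell\ge3$ and a function $u$ on $I\times\mathbb{R}^N$, we set
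\begin{equation}\label{defRY}
R_\ell g(y,z)=\ell\int_0^\infty e^{-\ell s}g(e^sy,z)\,ds,\qquad
Y(\ell)=\frac{\ell+\frac k2-1}{\ell^2}\int_I\int|\nabla_yR_\ell u|^2\,dx\,dt.
\end{equation}
We also fix a parameter $0<\theta<\alpha$, which will eventually be small, and define
\begin{equation}\label{exponents}
q=2+\theta,\qquad \frac1r=\frac12-\frac{\alpha}{2q},\qquad \beta=\frac bq,\qquad
\sigma=\begin{cases}b/q&\text{in (A)},\\ \alpha/(2q)&\text{in (B)}.\end{cases}
\end{equation}
Note that $0<\sigma<1$. We use the dual pair of norms
\[
\|u\|_S=\big\||y|^{-\beta}u\big\|_{L^q_IL^r_x},\qquad \|f\|_{S'}=\big\||y|^{\beta}f\big\|_{L^{q'}_IL^{r'}_x}.
\]

Our first tool is a linear estimate, which gains a power of $\ell$ on the discarded part.

\begin{theorem}[Smoothing estimate]\label{smoothing}
Assume (A) or (B), and let $I=[0,T]$. Let $u$ solve $iu_t+\Delta u=f$ with $u(0)=u_0\in L^2$ and $f\in S'$, both radial in $y$ in setting (B). Then, uniformly in $T>0$ and $\ell\ge3$,
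\begin{equation}\label{eq_smoothing}
\|u-R_\ell u\|_S\lesssim\ell^{-\sigma/2}\Big(\|u_0\|_{L^2}+Y(\ell)^{1/2}+\|f-R_\ell f\|_{S'}\Big).
\end{equation}
\end{theorem}

With this gain, the errors in the truncated virial identity are small compared with the quantities that the identity controls. Put $\kappa=b+\frac{k\alpha}{2}$, so that $\kappa>0$ always and $\kappa=2$ when $k=N$.

\begin{pro}[Scale-invariant Virial-Morawetz estimate]\label{virial}
Assume (A) or (B). There exist $c_0\in(0,1)$ and $C>0$ with the following property. Let $u$ solve \eqref{NLS} on $I=[0,T]$, let $L\ge3$, and define
\begin{equation}\label{defB}
B=1+M^{\frac{\alpha-\theta}{2}}\|u\|_S^\theta,\qquad \eta=B^2L^{-\sigma},\qquad
\Phi=M+\frac{J[u]}{L}+\sup_{\ell\ge L}Y(\ell).
\end{equation}
Then $\Phi<\infty$. If $\eta\le c_0$, then for every $\ell\ge L$
\begin{equation}\label{eq_virial}
Y(\ell)+\mu\kappa\frac{J[u]}{\ell}\le 2M+C\eta\,\Phi
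\qquad\text{and}\qquad
\frac{\big|J[u]-J[R_\ell u]\big|}{\ell}\le C\eta\,\Phi.
\end{equation}
\end{pro}

Our main result follows from a suitable choice of $L$.

\begin{theorem}\label{main}
Assume (A) or (B). Let $u_0\in L^2(\mathbb{R}^N)$ have mass $M$, and let $\epsilon>0$.
\begin{itemize}
\item[(i)] If $\mu=1$, then the solution of \eqref{NLS} is global, scatters, and satisfies
\[
\int_{\mathbb{R}}\int a\,|y|^{-b}|u|^{\alpha+2}\,dx\,dt\le C_\epsilon\, M(1+M)^{\gamma+\epsilon},\qquad
\gamma=\begin{cases}2\alpha/b&\text{in (A)},\\ 4&\text{in (B)}.\end{cases}
\]
\item[(ii)] If $\mu=-1$, $k=N$ and $M<M[Q]$, then the solution is global, scatters, and satisfies
\[
\int_{\mathbb{R}}\int a\,|x|^{-b}|u|^{\alpha+2}\,dx\,dt\le C_\epsilon\,\big(M[Q]-M\big)^{-1-\frac2b-\epsilon}.
\]
\end{itemize}
The constant $C_\epsilon$ depends only on $N$, $k$, $b$ and $\epsilon$. Moreover, each non-endpoint Strichartz norm of $u$ is bounded by a constant times a power of $1+M$ in case (i), and of $(M[Q]-M)^{-1}$ in case (ii).
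\end{theorem}

\begin{re}
If $a\equiv1$ and either $b=0$ or $k=N$, we claim novelty only for the bounds. For $b>0$ and $k<N$, or for rough time-dependent $a$, even global existence for large $L^2$ data appears to be new. In the latter case the equation has no conserved energy.
\end{re}

\begin{re}
We do not expect our exponents to be optimal, but the growth in (i) is faster than linear in general. Take $b=0$, $a\equiv1$ and $u_0=\lambda\varphi$, with $0\ne\varphi\in C_c^\infty$ radial and $\lambda\gg1$. Conservation of energy gives $\|\nabla u(t)\|_{L^2}\lesssim\lambda^{1+\alpha/2}$. By the local mass identity, a fixed ball retains mass $\gtrsim\lambda^2$ for $|t|\ll\lambda^{-\alpha/2}$. H\"older's inequality then yields $J[u]\gtrsim\lambda^{2+\alpha/2}\sim M^{1+1/N}$.
\end{re}

\begin{re}
We do not prove a polynomial bound for $b=0$ without any symmetry. In that case Galilean boosts and translations in $y$ rule out the gain in \eqref{eq_smoothing}. The argument also does not cover $N=1$, or $N=2$ with $b=0$.
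\end{re}

Section 2 collects the Strichartz estimates, the local theory and the properties of $R_\ell$. Theorem \ref{smoothing} is proved in Section 3. Section 4 contains the proofs of Proposition \ref{virial} and Theorem \ref{main}.

\section{Notation and preliminary estimates}

Implicit constants may depend on $N$, $k$, $b$, $\theta$ and the Lebesgue exponents in use. They are independent of $a$, of the solution, of $\ell$ and of the interval $I=[0,T]$. We write $\langle f,g\rangle=\int f\bar g\,dx$ and
\[
F(u)=a\,|y|^{-b}|u|^\alpha u.
\]
We denote by $F'(w)h$ the real derivative of $F$ at $w$ in the direction $h$. In setting (B), all scalar functions are understood to be radial in $y$. This property is preserved by $e^{it\Delta}$, $R_\ell$ and $F$.

\begin{de}\label{adm}
A triple $(\tilde q,\tilde r,\tilde\beta)$ with $2<\tilde q,\tilde r<\infty$ is \textit{admissible} if
\begin{equation}\label{scaling}
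\frac2{\tilde q}=N\Big(\frac12-\frac1{\tilde r}\Big)+\tilde\beta
\end{equation}
and either $0\le\tilde\beta<k/\tilde r$, or we are in setting (B) and $\tilde\beta=\frac1{\tilde r}-\frac12$. The corresponding \textit{admissible space} has the norm $\||y|^{-\tilde\beta}u\|_{L^{\tilde q}_IL^{\tilde r}_x}$.
\end{de}

In both settings $\alpha<2$ and $b\le\min\{k,2\}(1-\frac\alpha2)$. Since $q>2$, it follows that $2<r<\infty$ and $\beta<k/r$. The relation $N\alpha/2+b=2$ gives \eqref{scaling} for $(q,r,\beta)$. Hence $S$ is admissible.

\subsection{Weighted Strichartz estimates}

We use the Christ--Kiselev lemma \cite{CK} in the following form. Let $X_1$, $X_2$ be Banach spaces, and let $\mathcal T:L^{p_1}(I;X_1)\to L^{p_2}(I;X_2)$ be linear and bounded, with $p_1<p_2$. Then the retarded operator $g\mapsto[\mathcal T(\mathbf 1_{[0,t]}g)](t)$ is bounded between the same spaces, with norm at most $C(p_1,p_2)\|\mathcal T\|$.

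The next estimates are of a known type (compare \cite{KLS,TVZ}). We include the short proof.

\begin{lem}\label{strichartz}
Let $\tilde S$ and $\hat S$ be admissible spaces, and let
\begin{equation}\label{duhamel}
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-s)\Delta}f(s)\,ds.
\end{equation}
If $u_0\in L^2$ and $f\in\hat S'$, then $u\in C(I;L^2)$ and
\[
\|u\|_{L^\infty_IL^2_x}+\|u\|_{\tilde S}\lesssim\|u_0\|_{L^2}+\|f\|_{\hat S'}.
\]
\end{lem}

\begin{proof}
We claim that every admissible triple satisfies
\begin{equation}\label{decay}
\big\||y|^{-\tilde\beta}e^{it\Delta}g\big\|_{L^{\tilde r}}\lesssim|t|^{-2/\tilde q}\,\big\||y|^{\tilde\beta}g\big\|_{L^{\tilde r'}}.
\end{equation}

For $0\le\tilde\beta<k/\tilde r$, Pitt's inequality (see \cite{Be}) states that
\[
\big\||\xi|^{-\tilde\beta}\hat g\big\|_{L^{\tilde r}(\mathbb{R}^k)}\lesssim\big\||y|^{\tilde\beta}g\big\|_{L^{\tilde r'}(\mathbb{R}^k)}.
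\]
Up to unimodular factors, $e^{it\Delta_y}$ is a rescaled Fourier transform. It therefore obeys the same bound with the factor $|t|^{-k(1/2-1/\tilde r)-\tilde\beta}$. The usual dispersive estimate in $z$ and Minkowski's inequality now give \eqref{decay}.

In setting (B), the kernel of $e^{it\Delta_y}$ on radial functions has modulus $c|t|^{-1}|J_0(|y||y'|/2t)|$. The Bessel function satisfies $|J_0(s)|\lesssim|s|^{-1/2}$, so
\[
\big\||y|^{1/2}e^{it\Delta}g\big\|_{L^\infty}\lesssim|t|^{-\frac{N-1}{2}}\big\||y|^{-1/2}g\big\|_{L^1}.
\]
Interpolation with the $L^2$ isometry gives \eqref{decay} for $\tilde\beta=\frac1{\tilde r}-\frac12$.

Since $0<2/\tilde q<1$, the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality yield the homogeneous estimate and its dual. The Christ--Kiselev lemma gives the bound for the Duhamel term.
\end{proof}

We call a pair $(u_0,f)$ \textit{regular} if both functions are smooth and compactly supported in $\{y\ne0\}$. Regular pairs are dense in $L^2\times S'$, and for them the function \eqref{duhamel} belongs to $C^1(I;H^2)$.

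\begin{lem}\label{interp}
There is an admissible space $S_1$ such that
\[
\|h\|_S\le\big\||y|^{-1}h\big\|_{L^2_IL^2_x}^{\sigma}\|h\|_{S_1}^{1-\sigma}.
\]
\end{lem}

\begin{proof}
This is H\"older's inequality, with $S_1$ defined by
\[
\frac12-\frac1{q_1}=\frac{1}{1-\sigma}\Big(\frac12-\frac1q\Big),\qquad
\frac12-\frac1{r_1}=\frac{\alpha}{2q(1-\sigma)},\qquad
\beta_1=\frac{\beta-\sigma}{1-\sigma}.
\]
The relation \eqref{scaling} is affine in $(1/\tilde q,1/\tilde r,\tilde\beta)$ and holds for $(q,r,\beta)$ and $(2,2,1)$. Hence it holds for $(q_1,r_1,\beta_1)$. Clearly $q_1,r_1>2$.

In (A) we have $\beta_1=0$, and $r_1<\infty$ because $\alpha+b\le2<q$. In (B) we have $\beta_1=\frac1{r_1}-\frac12$, and $r_1<\infty$ because $\frac32\alpha\le2<q$. In both cases \eqref{scaling} shows that $q_1<\infty$.
\end{proof}

\subsection{Nonlinear estimates and local theory}

We have $\theta+2=q$, $q\beta=b$ and $\frac{\alpha-\theta}{2}+\frac qr=1$. H\"older's inequality therefore gives
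\begin{equation}\label{holder}
\int_I\int|y|^{-b}|u|^\alpha|g_1||g_2|\,dx\,dt\le\|u\|_{L^\infty_IL^2_x}^{\alpha-\theta}\|u\|_S^\theta\,\|g_1\|_S\|g_2\|_S.
\end{equation}
By a \textit{solution} of \eqref{NLS} on $I$ we mean a function $u\in C(I;L^2)\cap S$ that satisfies \eqref{duhamel} with $f=\mu F(u)$. By \eqref{holder} and Lemma \ref{strichartz}, a solution lies in every admissible space. In particular, the notion does not depend on $\theta$.

\begin{lem}[Local theory]\label{local}
Each $u_0\in L^2$ generates a unique solution on a maximal interval $[0,T_+)$, and its mass is conserved. If $\|u\|_S$ stays bounded as $T\uparrow T_+$, then $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to+\infty$.
\end{lem}

\begin{proof}
We have $|F(u)-F(v)|\lesssim|y|^{-b}(|u|^\alpha+|v|^\alpha)|u-v|$. Since $\theta>0$, estimate \eqref{holder} and Lemma \ref{strichartz} make the Duhamel map a contraction on
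\[
\big\{u\in C(I;L^2)\cap S:\ \|u\|_{L^\infty_IL^2_x}\le2\|u_0\|_{L^2},\ \|u\|_S\le2\rho\big\},
\]
provided that $\rho=\rho(M)$ is small and $\|e^{it\Delta}u_0\|_S\le\rho$. The last condition holds for small $T$. The same difference estimate on short intervals gives uniqueness.

The identity $\|u(t)\|_{L^2}^2=\|u_0\|_{L^2}^2+2\Im\int_0^t\langle f,u\rangle\,ds$ extends by density from regular pairs to $L^2\times S'$. It yields conservation of mass.

Finally, a uniform bound for $\|u\|_S$ places $F(u)$ in $S'$ on $[0,T_+)$. Then $e^{-it\Delta}u(t)$ is Cauchy in $L^2$ as $t\uparrow T_+$, and maximality forces $T_+=\infty$.
\end{proof}

\subsection{Averages over dilations}

Let $\Lambda=y\cdot\nabla_y$. Let $A$ be the self-adjoint generator of the unitary group $e^{isA}g=e^{ks/2}g(e^sy,z)$, so that $iA=\Lambda+\frac k2$. We always write $n=\ell+\frac k2$. On $L^2$,
\[
R_\ell=\ell\,(n-iA)^{-1},\qquad R_\ell^*=\ell\,(n+iA)^{-1}.
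\]
Since $\nabla_ye^{isA}=e^se^{isA}\nabla_y$, these operators preserve $H^2$ for $\ell\ge3$, and
\begin{equation}\label{commute}
\nabla_y(n\mp iA)^{-1}=(n\mp1\mp iA)^{-1}\nabla_y,\qquad
\Delta_y(n-iA)^{-1}=(n-2-iA)^{-1}\Delta_y.
\end{equation}
In particular, the spectral theorem gives
\begin{equation}\label{adjoint}
\|\nabla_yR_\ell^*g\|_{L^2}\le\|\nabla_yR_\ell g\|_{L^2},\qquad g\in H^1,
\end{equation}
and, for $u\in L^2(I;H^1)$,
\begin{equation}\label{Yspectral}
Y(\ell)=\int_I\Big\langle\frac{n-1}{(n-1)^2+A^2}\nabla_yu,\nabla_yu\Big\rangle\,dt.
\end{equation}

By a \textit{ray} we mean a curve $s\mapsto(t,e^sy,z)$. The coefficient $a$ is constant along rays, and $\Lambda$ is the derivative along them.

\begin{lem}\label{averages}
The operator $R_\ell$ is a contraction on $L^2$, $S$ and $S'$. If $g$ belongs to one of these spaces, then $R_\ell g$ is locally absolutely continuous along almost every ray, and
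\begin{equation}\label{resolvent}
\Lambda R_\ell g=-\ell\,(g-R_\ell g).
\end{equation}
Conversely, if $g$ is locally absolutely continuous along almost every ray and $g,\Lambda g\in S'$, then $R_\ell(g-\ell^{-1}\Lambda g)=g$.
\end{lem}

\begin{proof}
On the three spaces, the map $g\mapsto g(e^sy,z)$ has norm $e^{-ks/2}$, $e^{(\beta-k/r)s}$ and $e^{-(\beta+k/r')s}$, respectively. Each is at most $1$ for $s\ge0$, which proves the first claim. For \eqref{resolvent}, differentiate
\[
R_\ell g(e^\tau y,z)=\ell e^{\ell\tau}\int_\tau^\infty e^{-\ell s}g(e^sy,z)\,ds
\]
in $\tau$. The converse follows by integrating by parts in $s$ in \eqref{defRY}.
\end{proof}

\section{Proof of the smoothing estimate}

We begin with a virial inequality for the linear equation. The point is that the virial identities for $R_\ell u$, $R_{\ell+2}u,\dots$ telescope, while the sum of the corresponding observables is bounded on $L^2$.

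\begin{lem}[Summed virial identity]\label{telescope}
Let $u$ be given by \eqref{duhamel}, with $u_0\in L^2$ and $f\in S'$. Then
\begin{equation}\label{kato}
\sup_{\ell\ge3}Y(\ell)\lesssim\|u_0\|_{L^2}^2+\|f\|_{S'}^2,\qquad\lim_{\ell\to\infty}Y(\ell)=0.
\end{equation}
Moreover, for $\ell\ge3$, $\ell_j=\ell+2j$ and every integer $m\ge1$,
\begin{equation}\label{summed}
Y(\ell)-Y(\ell_m)+\sum_{j=0}^{m-1}\frac{2}{\ell_j^2}\Re\int_I\langle R_{\ell_j}f,\,iAR_{\ell_j}u\rangle\,dt\le2\|u\|_{L^\infty_IL^2_x}^2.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $(u_0,f)$ is regular. Consider the bounded self-adjoint operator
\[
G_\ell=\frac{A}{n^2+A^2}=\ell^{-2}R_\ell^*AR_\ell,\qquad 2iG_\ell=(n-iA)^{-1}-(n+iA)^{-1}.
\]
It commutes with $\nabla_z$. Using $u_t=i\Delta u-if$, we obtain
\[
\frac{d}{dt}\langle G_\ell u,u\rangle=\Re\langle\nabla_yu,\nabla_y(2iG_\ell u)\rangle+\frac{2}{\ell^2}\Re\langle R_\ell f,iAR_\ell u\rangle.
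\]
By \eqref{commute}, the first term on the right equals
\[
\Big\langle\Big(\frac{n-1}{(n-1)^2+A^2}-\frac{n+1}{(n+1)^2+A^2}\Big)\nabla_yu,\nabla_yu\Big\rangle.
\]
By \eqref{Yspectral}, its integral over $I$ is $Y(\ell)-Y(\ell+2)$. For every $\lambda\in\mathbb{R}$,
\[
\sum_{j\ge0}\frac{|\lambda|}{(n+2j)^2+\lambda^2}\le\frac1{2n}+\frac12\int_0^\infty\frac{|\lambda|\,ds}{s^2+\lambda^2}\le\frac16+\frac\pi4<1.
\]
Thus $\sum_{j<m}G_{\ell_j}$ has norm at most $1$ on $L^2$. Summing in $j$ and integrating over $I$ gives \eqref{summed} for regular pairs. For such pairs, \eqref{Yspectral} also shows that $Y(\ell)=O(1/\ell)$.

Now take $f=0$ and let $m\to\infty$. By density,
\begin{equation}\label{freekato}
\|\nabla_yR_\ell e^{it\Delta}u_0\|_{L^2_IL^2_x}\lesssim\ell^{1/2}\|u_0\|_{L^2}.
\end{equation}
Since $q'<2$, this estimate, the dual Strichartz estimate and the Christ--Kiselev lemma give the uniform bound in \eqref{kato}. The limit in \eqref{kato} follows from this bound and the case of regular pairs.

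Finally, $iAR_\ell=nR_\ell-\ell$ is bounded on $S$. Hence every term of \eqref{summed} is continuous in $(u_0,f)\in L^2\times S'$, and \eqref{summed} holds in general.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smoothing}]
By Lemmas \ref{strichartz}, \ref{averages} and \ref{telescope}, both sides of \eqref{eq_smoothing} are continuous in $(u_0,f)$. We may thus assume that this pair is regular. Write $w=R_\ell u$ and $h=u-w$, and note that $\|\nabla_yw\|_{L^2_IL^2_x}^2\sim\ell\, Y(\ell)$.

\textbf{Step 1. A Hardy estimate with a gain.}
By \eqref{resolvent}, $|h|\le\ell^{-1}|y||\nabla_yw|$. Therefore
\begin{equation}\label{hardy}
\big\||y|^{-1}h\big\|_{L^2_IL^2_x}\lesssim\ell^{-1/2}Y(\ell)^{1/2}.
\end{equation}

\textbf{Step 2. A Strichartz estimate without loss.}
From \eqref{commute} and the resolvent identity,
\[
\Delta_yw-R_\ell\Delta_yu=\ell\big[(n-2-iA)^{-1}-(n-iA)^{-1}\big]\Delta_yu=\frac2\ell R_\ell\Delta_yw.
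\]
Consequently,
\begin{equation}\label{eq_h}
ih_t+\Delta h=f-R_\ell f-\frac2\ell R_\ell\operatorname{div}_y\nabla_yw,\qquad\|h(0)\|_{L^2}\le2\|u_0\|_{L^2}.
\end{equation}

By \eqref{adjoint}, the estimate \eqref{freekato} remains true with $R_\ell^*$ in place of $R_\ell$. Its dual reads
\[
\Big\|\int_Ie^{-is\Delta}R_\ell\operatorname{div}_yg(s)\,ds\Big\|_{L^2}\lesssim\ell^{1/2}\|g\|_{L^2_IL^2_x}
\]
for vector fields $g$. In setting (B) we only use fields of the form $\tilde g(t,|y|,z)\,y/|y|$, whose divergence is radial in $y$. Since $q_1>2$, the homogeneous Strichartz estimate and the Christ--Kiselev lemma imply
\[
\Big\|\int_0^te^{i(t-s)\Delta}R_\ell\operatorname{div}_yg(s)\,ds\Big\|_{S_1}\lesssim\ell^{1/2}\|g\|_{L^2_IL^2_x}.
\]
We apply this with $g=\frac2\ell\nabla_yw$, and use Lemma \ref{strichartz} for the other terms in \eqref{eq_h}. This gives
\begin{equation}\label{hS1}
\|h\|_{S_1}\lesssim\|u_0\|_{L^2}+\|f-R_\ell f\|_{S'}+Y(\ell)^{1/2}.
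\end{equation}
Inserting \eqref{hardy} and \eqref{hS1} into Lemma \ref{interp} proves the theorem.
\end{proof}

\section{Proof of the scattering bounds}

We now combine the summed virial identity with the homogeneity of the nonlinearity in $y$. Throughout this section, $u$ is a solution of \eqref{NLS} on $I=[0,T]$, $J=J[u]$, and $B$ is given by \eqref{defB}.

By the Cauchy--Schwarz inequality, the bound $0\le a\le1$ and \eqref{holder},
\[
\int_I\int|F(u)||g|\lesssim J^{1/2}\Big(\int_I\int|y|^{-b}|u|^\alpha|g|^2\Big)^{1/2}\le(BJ)^{1/2}\|g\|_S.
\]
Together with Lemma \ref{strichartz}, this shows that
\begin{equation}\label{Fbound}
\|F(u)\|_{S'}\lesssim(BJ)^{1/2},\qquad\|u\|_S^2\lesssim M+BJ.
\end{equation}

The next lemma says that $R_\ell$ almost commutes with $F$.

\begin{lem}[Commutator estimate]\label{commutator}
Let $\ell\ge3$, $w=R_\ell u$, $h=u-w$ and $\mathcal E=R_\ell F(u)-F(w)$. Then
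\begin{align}
\|\mathcal E\|_{S'}+\|F(u)-R_\ell F(u)\|_{S'}&\lesssim B\|h\|_S+\ell^{-1}(BJ)^{1/2},\label{c1}\\
\big|J-J[w]\big|&\lesssim(BJ)^{1/2}\|h\|_S+B\|h\|_S^2,\label{c2}\\
\Re\int_I\langle F(w),iAw\rangle\,dt&=\kappa J[w].\label{c3}
\end{align}
\end{lem}

\begin{proof}
Since $R_\ell$ is a contraction on $L^2$ and on $S$, \eqref{holder} and \eqref{Fbound} give
\begin{equation}\label{differences}
\|F(u)-F(w)\|_{S'}+\|F'(w)h\|_{S'}\lesssim B\|h\|_S,\qquad\|F(w)\|_{S'}\lesssim(BJ)^{1/2}+B\|h\|_S.
\end{equation}
The map $\zeta\mapsto|\zeta|^\alpha\zeta$ is $C^1$, and $a$ is constant along rays. By Lemma \ref{averages} and the chain rule along rays,
\[
\Lambda F(w)=F'(w)\Lambda w-bF(w)=-\ell F'(w)h-bF(w)\in S'.
\]
The last part of Lemma \ref{averages}, applied to $F(w)$, now yields
\[
\mathcal E=R_\ell\Big[F(u)-F(w)-F'(w)h-\frac b\ell F(w)\Big].
\]
We also have $F(u)-R_\ell F(u)=F(u)-F(w)-\mathcal E$. Since $R_\ell$ is a contraction on $S'$, \eqref{c1} follows from \eqref{differences}.

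Estimate \eqref{c2} follows from \eqref{Fbound}, \eqref{differences} and the bound
\[
\big|J-J[w]\big|\lesssim\int_I\int\big(|F(u)|+|F(w)|\big)|h|.
\]

For \eqref{c3}, let $P=\frac{1}{\alpha+2}a|y|^{-b}|w|^{\alpha+2}$. Both $P$ and $\Lambda P=-bP+\Re\big(F(w)\overline{\Lambda w}\big)$ are integrable on $I\times\mathbb{R}^N$. Integration along rays gives $\iint\Lambda P=-k\iint P$. The left side of \eqref{c3} therefore equals
\[
(b-k)J[w]+\frac k2(\alpha+2)J[w]=\kappa J[w].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{virial}]
Since $F(u)\in S'$, the finiteness of $\Phi$ follows from \eqref{kato}. Fix $\ell\ge L$, and let $w$, $h$ and $\mathcal E$ be as in Lemma \ref{commutator}. We will repeatedly use that
\[
J\le\ell\,\Phi,\qquad B\ell^{-\sigma/2}\le\eta^{1/2}\le c_0^{1/2},\qquad 1\le B\le\ell,\qquad0<\sigma<1.
\]

\textbf{Step 1. The discarded part is small.}
By Theorem \ref{smoothing} and \eqref{c1},
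\[
\|h\|_S\lesssim\ell^{-\sigma/2}\Big(\Phi^{1/2}+B\|h\|_S+(B/\ell)^{1/2}\Phi^{1/2}\Big)
\lesssim\ell^{-\sigma/2}\Phi^{1/2}+c_0^{1/2}\|h\|_S.
\]
The norm $\|h\|_S$ is finite, so for $c_0$ small we can absorb the last term:
\begin{equation}\label{hsmall}
\|h\|_S\lesssim\ell^{-\sigma/2}\Phi^{1/2}.
\end{equation}

\textbf{Step 2. The nonlinear term for a single $\ell$.}
Inserting \eqref{hsmall} into \eqref{c1} and \eqref{c2}, we find
\begin{equation}\label{errors}
\|\mathcal E\|_{S'}\lesssim B\ell^{-\sigma/2}\Phi^{1/2},\qquad
\big|J-J[w]\big|\lesssim B\ell^{1-\sigma}\Phi.
\end{equation}
This proves the second inequality in \eqref{eq_virial}.

Next, $iAw=-\ell h+\frac k2w$ by \eqref{resolvent}. Hence \eqref{hsmall} and \eqref{Fbound} give
\[
\|iAw\|_S\lesssim\big(\ell^{1-\sigma/2}+B^{1/2}\ell^{1/2}\big)\Phi^{1/2}\lesssim B\ell^{1-\sigma/2}\Phi^{1/2}.
\]
Write $R_\ell F(u)=F(w)+\mathcal E$ and use \eqref{c3} and \eqref{errors}. For every $\ell\ge L$ we obtain
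\begin{equation}\label{single}
\Re\int_I\langle R_\ell F(u),iAR_\ell u\rangle\,dt=\kappa J+O\big(B^2\ell^{1-\sigma}\Phi\big).
\end{equation}

\textbf{Step 3. Summation.}
With $\ell_j=\ell+2j$, we have
\[
\sum_{j\ge0}\frac{2}{\ell_j^2}=\frac1\ell+O(\ell^{-2}),\qquad\sum_{j\ge0}\ell_j^{-1-\sigma}\lesssim\ell^{-\sigma}.
\]
Take $f=\mu F(u)$ in \eqref{summed}, apply \eqref{single} to each $\ell_j$, and let $m\to\infty$. By \eqref{kato} and conservation of mass,
\[
Y(\ell)+\mu\kappa\frac J\ell\le2M+C\frac{J}{\ell^2}+CB^2\ell^{-\sigma}\Phi.
\]
Since $J/\ell^2\le\Phi/\ell\le\eta\Phi$, this is the first inequality in \eqref{eq_virial}.
\end{proof}

It remains to choose $L$. Our choice depends on $\|u\|_S$, but only through a small power of it, which can then be absorbed.

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $u$ by $\bar u(-t)$, and $a$ by its time reversal, we see that it suffices to treat positive times. Let $I=[0,T]$ with $T<T_+$, so that $B<\infty$. Set
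\[
\delta=1\ \text{ in case (i)},\qquad\delta=1-\big(M/M[Q]\big)^{\alpha/2}\ \text{ in case (ii)}.
\]
In case (ii), $\delta\gtrsim M[Q]-M$. For a small constant $c_1\in(0,c_0]$, choose
\[
L=\big(B^2/(c_1\delta)\big)^{1/\sigma}.
\]
Then $L\ge3$ and $\eta=c_1\delta$, so Proposition \ref{virial} applies.

\textbf{Step 1. Coercivity.}
We claim that
\begin{equation}\label{coercive}
\delta\,\Phi\lesssim M+\eta\,\Phi.
\end{equation}
In case (i) this is immediate from the first inequality in \eqref{eq_virial}, because both terms on its left side are nonnegative and $\kappa>0$.

In case (ii) we are in setting (A) with $y=x$ and $\kappa=2$. We use Genoud's sharp Gagliardo--Nirenberg inequality \cite{G}, valid for $0<b<\min\{2,N\}$ and $g\in H^1$:
\[
\int|x|^{-b}|g|^{\alpha+2}\,dx\le\frac{\alpha+2}{2}\Big(\frac{\|g\|_{L^2}}{\|Q\|_{L^2}}\Big)^{\alpha}\|\nabla g\|_{L^2}^2.
\]
For almost every $t$, the function $R_\ell u(t)$ lies in $H^1$ and has mass at most $M$. Since $\ell+\frac N2-1\ge\ell$, we obtain $2J[R_\ell u]\le(1-\delta)\,\ell\,Y(\ell)$. The second inequality in \eqref{eq_virial} then gives
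\[
\frac{2J}{\ell}\le(1-\delta)Y(\ell)+C\eta\,\Phi,\qquad\ell\ge L.
\]
Combined with the first inequality in \eqref{eq_virial}, this yields $\delta\,Y(\ell)\le2M+C\eta\,\Phi$ for all $\ell\ge L$. These two estimates imply \eqref{coercive}.

For $c_1$ small, the last term in \eqref{coercive} can be absorbed, and $\Phi\lesssim M/\delta$. Therefore
\begin{equation}\label{JB}
J\le L\Phi\lesssim M\,B^{2/\sigma}\delta^{-1-1/\sigma}.
\end{equation}

\textbf{Step 2. Eliminating $B$.}
By \eqref{Fbound} and \eqref{JB}, $\|u\|_S^2\lesssim M(B/\delta)^{1+2/\sigma}$. Substituting this into the definition of $B$, we get
\[
B\lesssim1+M^{\alpha/2}(B/\delta)^{\tau},\qquad\tau=\frac\theta2\Big(1+\frac2\sigma\Big).
\]
As $\theta\to0$, the exponent $\sigma$ tends to $b/2$ in (A) and to $\alpha/4$ in (B). Hence $\tau\to0$. For $\theta$ so small that $\tau<1$, and because $1\le B<\infty$, we conclude that
\begin{equation}\label{Bbound}
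B^{1-\tau}\lesssim(1+M)^{\alpha/2}\delta^{-\tau}.
\end{equation}
Returning to \eqref{JB}, we arrive at
\begin{equation}\label{final}
J\lesssim M\,(1+M)^{\frac{\alpha}{\sigma(1-\tau)}}\;\delta^{-1-\frac1\sigma-\frac{2\tau}{\sigma(1-\tau)}}.
\end{equation}
As $\theta\to0$, the exponent of $1+M$ tends to $\gamma$. In case (ii), the exponent of $\delta$ tends to $-1-\frac2b$. We fix $\theta$ so that these exponents are within $\epsilon$ of their limits.

The bounds \eqref{Bbound} and \eqref{final} do not depend on $T$. By \eqref{Fbound}, the norm $\|u\|_S$ stays bounded as $T\uparrow T_+$. Lemma \ref{local} shows that $T_+=\infty$ and that $u$ scatters forward in time. Letting $T\to\infty$ in \eqref{final} gives the estimates in (i) and (ii). Finally, \eqref{Fbound} gives a polynomial bound for $\|F(u)\|_{S'}$, and Lemma \ref{strichartz} transfers it to every admissible norm of $u$.
\end{proof}

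\end{document}
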